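\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Pic}{Pic}

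\begin{document}

\title[Seshadri constants at arbitrary configurations]{Seshadri constants at arbitrary configurations of points on very general ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ and $L$ be ample line bundles on a smooth complex projective variety of dimension $n+1\ge 3$, and fix $r\geq 1$ and $\eta>0$. Let $X$ be a very general member of $|dH|$ with $d$ large. We prove that on the blow up of $X$ at \emph{any} $r$ distinct points, a class $L-\sum m_iE_i$ with real $m_i\ge\eta$ is nef exactly when its top self-intersection is nonnegative. Thus the Nagata--Biran--Szemberg equality holds on $X$ with no assumption on the position of the points. In particular, the global Seshadri constant of $L$ on $X$ is $(L^n\cdot X)^{1/n}$, which is irrational for most $d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. For distinct points $p_1,\ldots,p_r\in X$, the \emph{Seshadri constant} of $L$ is
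$$\varepsilon(X,L,p_1,\ldots,p_r):=\inf_C\frac{L\cdot C}{\sum_i\mult_{p_i}C},$$
where $C$ runs over the integral curves containing at least one of the points. The notion goes back to Demailly \cite{Dem}. This number never exceeds $(L^n/r)^{1/n}$, and it is called \emph{maximal} when equality holds.

As the points move, the Seshadri constant is largest at a very general configuration (see \cite{Ogu}), and much has recently been learned about this largest value. Laface and Ugaglia \cite{LU} found an irrational one-point constant, and further examples appear in \cite{MMSZ}. OpenAI proved the Nagata conjecture \cite{OAI1} and, in the qualitative form predicted by Nagata, Biran and Szemberg, the maximality of Seshadri constants at sufficiently many very general points of any polarized variety \cite{OAI2,OAI3}. Tevelev \cite{Tev} derived a version for the plane valuations studied in \cite{DHKRS}. Rollenske \cite{Rol} used it to prove maximality at a very general point of a very general surface of degree $d\ge 8$ in $\P^3$.

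These results do not control special points, where the constant can drop. Already for $r=1$ the smallest value, the \emph{global Seshadri constant}
$$\varepsilon(X,L):=\inf_{p\in X}\varepsilon(X,L,p),$$
is a separate problem. Strycharz-Szemberg and Szemberg \cite[Question 1.6]{SS} asked whether it is always rational. Farnik, Hanumanthu, Huizenga, Schmitz and Szemberg \cite{FHHSS} showed that a conjectural strengthening of the SHGH Conjecture would give irrational values on blow ups of $\P^2$.

In this paper we show, unconditionally, that a very general divisor $X$ of large degree in any smooth projective variety has no special points at all in this sense, and no special configurations of $r$ points either. In Theorem \ref{thm-main} we determine, on every $r$-point blow up of $X$, which classes $L-\sum m_iE_i$ are nef, for all real $m_i$ above a prescribed positive bound. The global Seshadri constant is then maximal, so the question of \cite{SS} has a negative answer. See Example \ref{ex} for an instance with Picard number one. We do not prove the conjecture of \cite{FHHSS}, and our results do not apply to blow ups of $\P^2$.

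Since $r$ points on $X$ depend on $nr$ parameters, we have to show that maximality fails only in codimension greater than $nr$. In Section \ref{sec-val} we prove that non-minimal monomial valuations have large codimension. As in \cite{OAI1,Tev}, we pass to the normal cone of a curve and obtain a real parameter by degenerating that curve. The new point is that such a degeneration can be found inside any given subvariety of small codimension. In Section \ref{sec-div} we degenerate $X$ to a singular divisor and zoom in at the points. This produces hypersurfaces in weighted affine space, which we treat using Section \ref{sec-val} and the cyclic cover argument of \cite{Rol}.

The empty set has infinite codimension. We often use that, under a holomorphic map of manifolds, every component of the preimage of an irreducible subvariety of codimension at most $c$ has codimension at most $c$.

\section{Maximality at arbitrary points}

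Let $Y$ be a smooth projective variety of dimension $n+1\ge3$, with ample line bundles $H$ and $L$. For a smooth divisor $X\in|dH|$ and distinct points $p_1,\ldots,p_r\in X$, let $E_1,\ldots,E_r$ be the exceptional divisors of $\Bl_{p_1,\ldots,p_r}X$. We also write $L$ for its pull-backs. If $L-\sum m_iE_i$ is nef, then $\sum m_i^n\le L^n\cdot X$.

\begin{question}
Can this inequality be sufficient for nefness at every choice of the points?
\end{question}

Our main result gives a positive answer in large degree.

\begin{theorem}\label{thm-main}
Let $r\ge1$ and $\eta>0$. There is a number $d_0=d_0(Y,H,L,r,\eta)$ such that the following holds for $d\ge d_0$ and very general $X\in|dH|$. For all distinct points $p_1,\ldots,p_r\in X$ and all real numbers $m_1,\ldots,m_r\ge\eta$,
$$L-\sum_{i=1}^r m_iE_i\ \text{ is nef}\quad\Longleftrightarrow\quad \sum_{i=1}^r m_i^n\le L^n\cdot X.$$
\end{theorem}

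Taking equal multiplicities gives the following.

\begin{corollary}
Fix $r\geq 1$. If $d\gg0$ and $X\in|dH|$ is very general, then
$$\varepsilon(X,L,p_1,\ldots,p_r)=\left(\frac{d\,L^n\cdot H}{r}\right)^{1/n}$$
for all distinct $p_1,\ldots,p_r\in X$. In particular $\varepsilon(X,L)\notin\QQ$ unless $d\,L^n\cdot H$ is an $n$-th power.
\end{corollary}

\begin{remark}
The number $d_0$ must grow with $r$, since many points on one curve have a submaximal Seshadri constant. We do not know whether $d_0$ can be chosen independently of $\eta$.
\end{remark}

We will check nefness by bounding the multiplicities of divisors, using the following standard criterion.

\begin{lemma}\label{lem-nef}
Let $L$ be ample on a smooth projective variety $X$ of dimension $n\ge2$, and let $m_i>0$ satisfy $\sum m_i^n=L^n$. Suppose that for $N\gg0$ no nonzero section of $NL$ has multiplicity greater than $Nm_i$ at $p_i$ for all $i$. Then $L-\sum t_iE_i$ is nef whenever $0\le t_i\le m_i$.
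\end{lemma}

\begin{proof}
Let $D=L-\sum t_iE_i$ with rational $0<t_i<m_i$, and let $N$ be large and divisible. A section of $ND$ is determined by its Taylor coefficients of orders between $Nt_i$ and $Nm_i$ at the points $p_i$. Hence
$$h^0(ND)\le \sum_i(m_i^n-t_i^n)\frac{N^n}{n!}+O(N^{n-1})=\chi(ND)+O(N^{n-1}).$$
For $j\ge2$ we have $H^j(ND)=H^j(X,NL)=0$, so $h^1(ND)=O(N^{n-1})$. By \cite[Theorem A]{dFKL}, if $D$ is not ample and $A$ is very ample, then for small rational $t>0$ some higher cohomology of the multiples of $D-tA$ grows like $N^n$. Take for $A$ a multiple of $L-\delta\sum E_i$ with $\delta>0$ small. Then $D-tA$ is proportional to a class of the same form as $D$, so there is no such growth. Thus $D$ is ample, and we pass to the limit.
\end{proof}

\section{The codimension of non-minimal valuations}\label{sec-val}

In this section we fix an integer $c\ge0$ and put
$$e=c+1,\qquad k=2c+2.$$
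We use variables $x_1,\ldots,x_{n-1},y$. Given an $n$-tuple $\mathbf a$ of positive real numbers, give the monomial with exponent $\alpha$ the weight $\sum\alpha_i/a_i$. Let $\deg_{\mathbf a}f$ and $\ord_{\mathbf a}f$ be the largest and the smallest weight of a monomial of $f$. Let $\cJ_T$ be the space of polynomials of degree less than $T$ in one variable. For $\varphi\in\cJ_T^{n-1}$ write
$$f^\varphi=f\Big(x_1,\ldots,x_{n-1},\,y+\sum_i\varphi_i(x_i)\Big).$$

\begin{definition}
For real numbers $0<N<N'$, let $B(\mathbf a,\mathbf b;N,N')$ be the set of $\varphi\in\cJ_T^{n-1}$ for which some polynomial $f\ne0$ has $\deg_{\mathbf a}f\le N$ and $\ord_{\mathbf b}f^\varphi\ge N'$.
\end{definition}

This set is defined by a rank condition, so it is closed. Rescaling $y$ shows that it is a cone, so each of its components contains $0$.

\subsection{Two variables} We begin with $n=2$.

\begin{proposition}\label{prop-plane}
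Let $a,s,m>0$ satisfy $m\ge a+\max\{a,ks\}$, and let $T\ge m^2/(as)$. Then $B\big((a,s),(m,as/m);N,N'\big)$ has codimension greater than $c$ in $\cJ_T$.
\end{proposition}

For $c=0$ and $a=s=1$, this is the minimality of very general plane valuations with ratio of weights $m^2\ge9$; compare \cite[Theorem C]{Tev}.

Rescaling the weights, we assume $a=1$. Until the end of the proof, $\deg$ refers to $(1,s)$ and $\ord$ refers to $(m,s/m)$. For a rational function of $x$, the symbol $\ord_p$ is the usual order at $p\in\P^1$. Put
$$\kappa=\max\{1,ks\},\qquad\gamma=(1+\kappa)/s,$$
so that $m\ge1+\kappa=s\gamma$ and $\gamma>k$.

For $\alpha\in\CC^e$ let $D_\alpha(u)=u^k\big(1+\sum_{i=1}^e\alpha_iu^{1-2i}\big)$, a polynomial in $u$. For $\xi=(\alpha^+,\alpha^-)\in\CC^{2e}$ write
$$D=D_{\alpha^+}(x-1)\,D_{\alpha^-}(x+1)=P^2+Q,$$
with $P(x)$ monic of degree $k$ and $Q(x)$ of degree less than $k$. Their coefficients are polynomials in $\xi$. Our curves are defined by
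$$g=(y+P)^2-D=y^2+2Py-Q,\qquad \deg g=\gamma.$$
For $\xi=0$ we get the line $y=0$ and a second component, which meets it at $x=\pm1$.

\subsection{Poles of limit functions} We let $\xi$ tend to $0$ in a special way. Fix positive integers $b_+,b_-$, and for $\zeta=(\zeta_1,\ldots,\zeta_e)$ define $\xi(\zeta)$ by
$$\alpha_i^{\pm}=\zeta_i^{(2i-1)b_\pm}.$$
Put
$$\theta_1=\frac{\kappa b_-}{b_++b_-},\qquad\theta_{-1}=\frac{\kappa b_+}{b_++b_-},\qquad\theta_\infty=1,$$
and $\theta_p=0$ at all other points of $\P^1$. The next lemma gives a bound which does not depend on how $\zeta$ approaches $0$.

\begin{lemma}\label{lem-poles}
Let $\zeta$ be a nonzero tuple of elements of $\tau\CC[[\tau]]$, and take $\xi=\xi(\zeta)$. In $R=\CC[x,(x^2-1)^{-1}][[\tau]]$, let $\sqrt D$ be the root congruent to $(x^2-1)^e$ modulo $\tau$. Suppose $f\in\CC[[\tau]][x,y]$ is not divisible by $g$ and $\deg f\le N$. Then $f(x,\sqrt D-P)\neq0$, and the coefficient of its lowest power of $\tau$ has a pole of order at most $\theta_pN$ at each $p\in\P^1$.
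\end{lemma}

\begin{proof}
Let $f_1=f(x,\sqrt D-P)$ and $f_2=f(x,-\sqrt D-P)$. Then $f_1=A+B\sqrt D$ and $f_2=A-B\sqrt D$, with $A,B\in\CC[[\tau]][x]$ not both zero. Let $\ell_\pm=b_\pm\min_i\ord_\tau\zeta_i$.

Fix a sign, and put $u=x\mp1$ and $\ell=\ell_\pm$. The expansions of $A$, $B$ and $\sqrt D$ involve only monomials $\tau^ju^i$ with $j\ge0$ and $j+\ell i\ge0$. On such series, $v_\lambda=\min(j+\lambda i)$ is a valuation for $0\le\lambda\le\ell$. The $v_\ell$-initial form of $D$ is a constant times
$$u^k\Big(1+\sum_i\bar\alpha_i(\tau^\ell/u)^{2i-1}\Big),$$
with $\bar\alpha_i\in\CC$ not all zero. It has odd order in $u$. So the initial forms of $A^2$ and $B^2D$ differ, and those of $A$ and $\pm B\sqrt D$ cannot cancel. Thus $f_1,f_2\ne0$ and $v_\ell(f_1)=v_\ell(f_2)$.

Let $\bar f_j$ be the lowest coefficient of $f_j$, and let $o_j^\pm=\ord_{\pm1}\bar f_j$. The function $F_j(\lambda)=v_\lambda(f_j)$ is concave and piecewise linear on $[0,\ell]$, with initial slope $o_j^\pm$. The sum $F_1+F_2$ is nondecreasing, because $f_1f_2$ is a polynomial in $u$. It follows that
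$$-2o_1^\pm\le-2F_1'\le F_2'-F_1'\le 2F_2'\le2o_2^\pm.$$
The integral of the middle term over $[0,\ell]$ is $\Lambda=\ord_\tau f_1-\ord_\tau f_2$, which is independent of the sign. Hence
\begin{equation}\label{eq-slopes}
-o_1^\pm\le\frac{\Lambda}{2\ell_\pm}\le o_2^\pm .
\end{equation}

Next consider $x=\infty$. After division by $(x^2-1)^e$, the series $P$, $Q$ and $\sqrt D$ have coefficients regular at $\infty$, and $\sqrt D+P$ has constant term $2$. So the coefficients of $\sqrt D-P=Q/(\sqrt D+P)$ are regular at $\infty$, and those of $\sqrt D+P$ have poles of order at most $k$. Therefore $\bar f_1$ and $\bar f_2$ have poles of order at most $N$ and $\kappa N$ there. Since $\bar f_2$ is regular outside $\{\pm1,\infty\}$, we get $o_2^++o_2^-\le\kappa N$. By \eqref{eq-slopes},
$$\frac\Lambda2\Big(\frac1{\ell_+}+\frac1{\ell_-}\Big)\le\kappa N,$$
and so $-o_1^\pm\le\Lambda/(2\ell_\pm)\le\theta_{\pm1}N$.
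\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-plane}]
Suppose the set has a component $Z$ of codimension at most $c$.

\emph{Step 1: the normal cone.} The open interval $\big(\gamma(m-1-\kappa),\gamma(m-1)\big)$ has length greater than $k$. Choose $c+1$ integers $l$ in it, and let $\Psi$ be the span of the corresponding functions $(x-1)^{-l}$. For small $\xi,x,w$ let
$$y_\xi(x,w)=\sqrt{D+w}-P,$$
on the branch with $y_0(x,0)=0$. Then $g(x,y_\xi(x,w))=w$. Near the origin of $\CC^{2e}\times\Psi$, consider the map to $\cJ_T$ which sends $(\xi,\psi)$ to the truncation of $y_\xi(x,\psi(x))$. Let $\Sigma$ be a component of the preimage of $Z$ through the origin. It has codimension at most $c$.

Let $\Sigma_0$ be the fiber at $t=0$ of the closure of
$$\{(\xi,\psi,t): t\ne0,\ (\xi,t\psi)\in\Sigma\}.$$
It contains the origin and has pure dimension $\dim\Sigma$.

Order monomials by $\deg$, breaking ties by the exponent of $y$. The leading term of $g$ is $y^2$ or $2x^ky$, independently of $\xi$. Let $V_j$ be the span of the monomials of degree at most $N-j\gamma$ which are not divisible by this term. Every $f$ with $\deg f\le N$ can be written as $\sum_jf_jg^j$ with $f_j\in V_j$.

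Suppose $(\xi,t\psi)\in\Sigma$ with $t\neq0$, and let $f$ be a polynomial witnessing this. Terms $x^i$ with $i\ge T$ have order at least $\ord y$, so the truncation is harmless. Substitute $y=y_\xi(x,t(\psi+w))$ in $f$ and absorb $t^j$ into $f_j$. We obtain $f_j\in V_j$, not all zero, with
\begin{equation}\label{eq-cone}
\ord\ \sum_jf_j\big(x,y_\xi(x,t(\psi+w))\big)\,(\psi+w)^j\ \ge\ N',
\end{equation}
where $w$ takes the place of $y$ in $\ord$. The existence of such $f_j$ is a rank condition on a holomorphic matrix. So it persists at $t=0$ for all $(\xi,\psi)\in\Sigma_0$.

\emph{Step 2: degenerating the curve.} Since $\dim\Psi=c+1$, there is a point $(0,\psi)\in\Sigma_0$ with $\psi\ne0$. Let $l$ be the order of the pole of $\psi$. We have $l/\gamma+1<m<l/\gamma+1+\kappa$, so we can choose $b_\pm$ such that
$$m':=l/\gamma+\theta_{-1}+1\qquad\text{satisfies}\qquad m\le m'<mN'/N.$$
The set of $\zeta\in\CC^{c+1}$ with $(\xi(\zeta),\psi)\in\Sigma_0$ has positive dimension at $0$. Choose a nonconstant holomorphic arc $\zeta(\tau)$ in it with $\zeta(0)=0$. Along this arc, \eqref{eq-cone} holds at $t=0$ for some $f_j\in V_j\otimes\CC[[\tau]]$, not all zero.

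Let $h=\sum_jh_j(x)w^j$ be the coefficient of the lowest power of $\tau$ in $\sum_jf_j(x,\sqrt D-P)w^j$. By Lemma \ref{lem-poles} and \eqref{eq-cone}, we have $h\ne0$ and
\begin{equation}\label{eq-h}
-\ord_ph_j\le\theta_p(N-j\gamma)\ \text{ for all }p,j,\qquad\ord h(x,\psi+w)\ge N'.
\end{equation}

\emph{Step 3: counting zeros.} For a nonzero $q=\sum q_jw^j\in\CC(x)[w]$ put
$$\delta_p(q)=\max_j\,(j\gamma\theta_p-\ord_pq_j),\qquad\delta(q)=\sum_{p\ne0}\delta_p(q).$$
By Gauss's lemma $\delta$ is additive on products. Note that $\sum\theta_p=s\gamma$ and $l-\gamma\theta_1=\gamma(m'-s\gamma)\ge0$. Hence $\delta(h)\le s\gamma N$ and $\delta(w-\psi)=\gamma m'$. Write $h=(w-\psi)^bq$ with $q(x,\psi)\ne0$. Then
$$\delta(q)\le\gamma(sN-bm').$$
The coefficients $q_j$ are regular at $0$. So $q_j\ne0$ implies $\sum_{p\neq0}\ord_pq_j\le0$, and thus $js\gamma^2\le\delta(q)$.

The function $q(x,\psi)$ has a pole of order at most $\delta_p(q)$ at $p\ne0,1$. At $1$ it has a pole of order at most $\delta_1(q)+(l-\gamma\theta_1)\deg_wq$. Its order $i$ at $0$ therefore satisfies
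$$i\le\delta(q)+\gamma(m'-s\gamma)\frac{\delta(q)}{s\gamma^2}=\frac{m'\delta(q)}{s\gamma}\le m'\Big(N-\frac{bm'}s\Big).$$
The monomial $x^iw^b$ occurs in $h(x,\psi+w)$, and its order is
$$\frac im+\frac{bm}s\le\frac{m'}m\Big(\frac i{m'}+\frac{bm'}s\Big)\le\frac{m'N}{m}<N'.$$
This contradicts \eqref{eq-h}.
\end{proof}

\subsection{More variables} We now change the weights two at a time.

\begin{proposition}\label{prop-space}
Let $0<a_1,\ldots,a_{n-1}\le1\le s$ and $m\ge1+ks$. Suppose $T=m^n/(sa_1\cdots a_{n-1})$ is an integer. Put $\mathbf a=(a_1,\ldots,a_{n-1},s)$ and $\mathbf b=(m,\ldots,m,m/T)$. Then $B(\mathbf a,\mathbf b;N,N')$ has codimension greater than $c$ in $\cJ_T^{n-1}$.
\end{proposition}

\begin{proof}
For $0\le j\le n-1$ put
$$s_j=sa_1\cdots a_j/m^j,\qquad\mathbf a_j=(m,\ldots,m,a_{j+1},\ldots,a_{n-1},s_j).$$
Let $B_j\subset\cJ_T^{n-1-j}$ be the part of $B(\mathbf a_j,\mathbf b;N,N')$ where $\varphi_1=\cdots=\varphi_j=0$. Since $\mathbf a_{n-1}=\mathbf b$, the set $B_{n-1}$ is empty. So it is enough to show that if $B_{j-1}$ has a component $Z$ of codimension at most $c$, then so does $B_j$.

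The set of $\varphi\in\cJ_T$ with $(\varphi,0)\in Z$ is nonempty and has codimension at most $c$. Apply Proposition \ref{prop-plane} to $(a_j,s_{j-1})$ and all rational pairs of bounds. We find $\varphi$ in this set such that
\begin{equation}\label{eq-min}
\ord_{(m,s_j)}f^\varphi\le\deg_{(a_j,s_{j-1})}f\qquad\text{for all }0\ne f\in\CC[x_j,y].
\end{equation}
Let $W$ be the space of all $f^{(\varphi,0)}$ with $\deg_{\mathbf a_{j-1}}f\le N$. For $\lambda>0$ let $\rho_\lambda$ be the substitution $x_j\mapsto\lambda^{s_j/m}x_j$, $y\mapsto\lambda y$. As $\lambda\to0$, the spaces $\rho_\lambda W$ converge to the space $W_0$ of initial forms. The space $W$ is graded by the monomials in the other variables. Applying \eqref{eq-min} to each graded piece shows that $\deg_{\mathbf a_j}\le N$ on $W_0$.

The tangent cone at $0$ of $\{\psi:(\varphi,\psi)\in Z\}$ has codimension at most $c$. We claim that it lies in $B_j$. Up to a nonzero scalar, each of its points $\psi$ is a limit of points $\psi_\nu$ with $(\varphi,\lambda_\nu\psi_\nu)\in Z$ and $0<\lambda_\nu\to0$. So there are nonzero $f_\nu\in\rho_{\lambda_\nu}W$ with $\ord_{\mathbf b}f_\nu^{\psi_\nu}\ge N'$. After normalization, a subsequence converges to a nonzero $f\in W_0$ with $\ord_{\mathbf b}f^\psi\ge N'$. Hence $\psi\in B_j$.
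\end{proof}

\section{Divisors of large degree}\label{sec-div}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $c=nr$ and $k=2c+2$. Multiply $L$ and $\eta$ by the same large integer. We may then assume that $\eta\ge1+2k$, that $L$ is very ample, and that $L-\sum E_i$ is very ample on the blow up of $Y$ at any $r$ distinct points. Put $V=d\,L^n\cdot H$.

Nefness is a closed condition, and it is preserved when the $m_i$ decrease. So for $V>r\eta^n$ it suffices to treat the countably many tuples with
\begin{equation}\label{eq-weights}\tag{$\ast$}
m_i\ge1+2k,\qquad m_i^n\in\QQ,\qquad\sum_im_i^n=V.
\end{equation}
Let $\cT$ be the variety of tuples $(p_1,\ldots,p_r,F)$, where $F\in H^0(Y,dH)$ and the $p_i$ are distinct smooth points of the divisor $F=0$. For large $d$ it is smooth and irreducible of dimension $h^0(dH)+nr$. Given $N\geq1$, put $\mu_i=\lfloor Nm_i\rfloor+1$. Let $\cB\subset\cT$ be the locus where the map of vector bundles
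$$H^0(NL)/F\cdot H^0(NL-dH)\longrightarrow\bigoplus_i NL\otimes\OO_{Y,p_i}/\big((F)+\fm_{p_i}^{\mu_i}\big)$$
is not injective.

In Proposition \ref{prop-codim} we show that $\cB$ has codimension greater than $nr$. So it does not dominate $H^0(dH)$, and a very general $F$ avoids the images of all these loci. For $N\gg0$ every section of $NL$ on $X$ extends to $Y$, so Lemma \ref{lem-nef} applies at every configuration of points.
\end{proof}

It remains to prove the following statement, with the notation and normalizations just made.

\begin{proposition}\label{prop-codim}
There is a number $d_0$ such that, for all $d\ge d_0$, all $m_i$ satisfying \eqref{eq-weights} and all $N$, the locus $\cB$ has codimension greater than $c=nr$ in $\cT$.
\end{proposition}

\subsection{Weighted affine hypersurfaces}\label{ssec-local} We first treat a local model. Here $c\ge0$ is arbitrary and $k=2c+2$. Let $s,J$ be positive integers and let $\omega\ge1$. Give the variables the weights
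\begin{equation}\label{eq-w}
w(x_1)=\cdots=w(x_{n-2})=1,\qquad w(x_{n-1})=w(x_n)=\omega,\qquad w(y)=1/s.
\end{equation}
Let $A_N\subset\CC[x_1,\ldots,x_n,y]$ be the span of the monomials of weight at most $N$, and let $\fm$ be the ideal of the origin. Put
$$U=\{F\in A_{J\omega}:F(0)=0,\ \partial_yF(0)=1\}.$$
Let $U(N,\mu)$ be the closed set of $F\in U$ for which some $P\in A_N\setminus F\cdot A_{N-J\omega}$ lies in $(F)+\fm^\mu$.

\begin{lemma}\label{lem-local}
Suppose $m=(Js/\omega)^{1/n}\ge1+ks$ and $\mu>Nm>0$. Then $U(N,\mu)$ has codimension greater than $c$ in $U$.
\end{lemma}

\begin{proof}
Let $Z$ be a component of codimension at most $c$. It is preserved by rescalings of the variables, followed by renormalization of $F$, and by $\mathrm{GL}_2$ acting on $x_{n-1},x_n$. Since $t^{-1}F(t^2x,ty)\to y$ as $t\to0$, it contains $y$. As $J\ge m^2/s>c$, it then contains $y-\Phi(x_{n-1},x_n)$ for some nonzero form $\Phi$ of degree $J$. The closure of the $\mathrm{GL}_2$-orbit of $\Phi$ contains $x_n^J$, so $y-x_n^J\in Z$. Therefore $Z$ meets the space of polynomials
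$$F=y-x_n^J-\sum_{i<n}\varphi_i(x_i),\qquad\varphi_i\in\cJ_J,\quad\varphi_i(0)=0,$$
in codimension at most $c$.

These hypersurfaces are cyclic covers, and we take norms as in \cite{Rol}. Let $F\in Z$ be of this form, with $P$ as in the definition of $U(N,\mu)$. Since $F$ has weighted degree exactly $J\omega$, it does not divide $P$. So $p=P(x,x_n^J+\sum\varphi_i)$ is nonzero and has multiplicity at least $\mu$ at the origin. In the product
$$\prod_{\zeta^J=1}P(x_1,\ldots,x_{n-1},\zeta x_n,y),$$
replace $x_n^J$ by $y-\sum\varphi_i$. The result is a polynomial $f(x_1,\ldots,x_{n-1},y)\in A_{JN}$ with
$$f^\varphi(x_1,\ldots,x_{n-1},x_n^J)=\prod_{\zeta^J=1}p(x_1,\ldots,x_{n-1},\zeta x_n)\neq0.$$
Every monomial $x^\alpha y^j$ of $f^\varphi$ thus has $|\alpha|+Jj\ge J\mu$. This means that
$$\varphi\in B\big((1,\ldots,1,1/\omega,s),\,(m,\ldots,m,m/J);\,JN,\,J\mu/m\big).$$
This set is stable under adding constants to the $\varphi_i$, so it has a component of codimension at most $c$. That contradicts Proposition \ref{prop-space}.
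\end{proof}

\subsection{Choosing the weights} We return to Proposition \ref{prop-codim}, with $c=nr$. Suppose $(p_1,\ldots,p_r,F_*)$ lies on a component of $\cB$ of codimension at most $c$. Below, ``$d$ large'' and $O(1)$ depend only on $Y,H,L$ and $r$.

Fix an integer $s\ge60L^{n+1}$, independent of $d$, such that $H-\frac{11L^n\cdot H}{s}L$ is ample. Put $s_i=s$ if $m_i\ge1+ks$, and $s_i=2$ otherwise. Define
$$J_i=\lfloor m_i^n/s_i\rfloor+1,\qquad\omega_i=J_is_i/m_i^n,\qquad\Delta_i=J_i\omega_i.$$
Then $\omega_i$ is rational, and
\begin{equation}\label{eq-bounds}
m_i\ge1+ks_i,\quad1<\omega_i\le2,\quad c<J_i\le V/s+O(1),\quad s_i\Delta_i\le4m_i^n.
\end{equation}

Choose general sections $x_1,\ldots,x_{n-2},\sigma\in H^0(L)$ and $x_n\in H^0(5L)$ vanishing at all the $p_i$. By Bertini's theorem,
$$S=\{x_1=\cdots=x_{n-2}=\sigma=0\}\quad\text{and}\quad\Gamma=S\cap\{x_n=0\}$$
are a smooth irreducible surface and curve, and $\Gamma$ is transversal to $F_*=0$ at the $p_i$. Trivialize $L$ and $H$ near $p_i$, and put
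$$y=F_*,\qquad x_{n-1}=\sigma-\beta y^{s_i},$$
where $\beta\in\CC^*$ is general. Then $x_1,\ldots,x_n,y$ are local coordinates at $p_i$. We give them the weights \eqref{eq-w} with parameters $s_i,\omega_i$, and write $\ord_i$ for the smallest weight in a Taylor expansion. Since $\omega_i>1$, the initial form of $\sigma$ is $\beta y^{s_i}$, which has weight $1$.

Let $q=h^1(\OO_Y)=h^1(\OO_S)$ and $t=2(c+q+1)$. Let $\cI\subset\OO_Y$ be the ideal of functions with $\ord_i>\Delta_i$ for all $i$.

\begin{lemma}\label{lem-jets}
For large $d$, we have $H^j(\cI(dH-bL))=0$ for $j>0$ and $0\le b\le n+t$.
\end{lemma}

\begin{proof}
The ideals $\cI$ form a flat family over $\beta\in\CC$, so by semicontinuity we may take $\beta=0$. Then $x_1,\ldots,x_n$ are global equations of $\Gamma$. By \eqref{eq-bounds}, the stalk of $\OO_Y/\cI$ at $p_i$ is spanned by the $x^\alpha y^j$ with $|\alpha|\le2J_i$ and $j\le4m_i^n$.

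For $0\le b'\le10V/s+O(1)$ and large $d$, Kodaira vanishing applies to $dH-b'L$. By the Koszul complex, all sections of $(dH-b'L)|_\Gamma$ extend to $Y$. The degree of this bundle exceeds $\sum_i(4m_i^n+1)$ by
$$V-5b'L^{n+1}-r\ge V/6-O(1),$$
and the genus of $\Gamma$ is fixed. So a section of $dH-b'L$ can have arbitrary jets of order $\lfloor4m_i^n\rfloor$ along $\Gamma$ at all the $p_i$. Multiplying such sections by $x^\alpha$ and using induction on $|\alpha|$, we see that $H^0(dH-bL)$ surjects onto $H^0((\OO_Y/\cI)(dH-bL))$. The lemma follows.
\end{proof}

\subsection{Singular divisors} Let
$$W=\{G\in H^0(dH):\ord_iG\ge\Delta_i\text{ for all }i\},$$
and let $\ini_iG$ be the part of $G$ of weight $\Delta_i$ at $p_i$. We call $G\in W$ \emph{good} if
\begin{itemize}
\item $C=S\cap\{G=0\}$ is an integral curve, and
\item for every $i$, the binary form of degree $J_i$ obtained from $\ini_iG$ by setting $x_1=\cdots=x_{n-2}=y=0$ is nonzero.
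\end{itemize}

\begin{lemma}\label{lem-good}
For large $d$, every $G$ outside a countable union of subvarieties of $W$ of codimension greater than $c$ is good.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-jets}, the second condition fails at $p_i$ in codimension $J_i+1>c$.

For the first, take a smooth curve $\Theta\subset S$ which is cut out by a section of $tL$ and misses the $p_i$. Its genus $g$ is independent of $d$, and $g\ge(t-1)(t-2)/2\geq t/2$ since $K_S+3L$ is nef. By Lemma \ref{lem-jets} and the Koszul complex, $W\to H^0(\Theta,dH)$ is surjective. Put $\delta=dH\cdot\Theta$. For large $d$, the series $|dH|_\Theta|$ has dimension $\delta-g>c$, so we may assume $G|_\Theta\ne0$.

If $C$ is not integral, it cuts out a divisor $D_1+D_2$ on $\Theta$, where $t\le\deg D_1\le\deg D_2$ and both classes come from $\Pic S$. The divisor $D_2$ is nonspecial for large $d$. By Riemann--Roch or Clifford's theorem, $\dim|D_1|\le\deg D_1-t/2$. Such divisors form countably many families of dimension at most
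$$q+(\deg D_1-t/2)+(\deg D_2-g)=\delta-g-c-1.\qedhere$$
\end{proof}

\begin{lemma}\label{lem-flag}
Suppose $G$ is good and $P\in H^0(NL)$ is not divisible by $G$. Then there is an index $i$ such that $P$ is not congruent modulo $G$ to a germ with $\ord_i>N$.
\end{lemma}

\begin{proof}
Cut $X_0=\{G=0\}$ successively by $x_1,\ldots,x_{n-2},\sigma$ to obtain complete intersections $X_0\supset X_1\supset\cdots\supset X_{n-1}=C$. They are all integral. Indeed, if the ample Cartier divisor $X_{j+1}\subset X_j$ is integral, then every component of $X_j$ contains it, and $X_j$ is regular at its generic point.

Filter the local rings at $p_i$ by $\ord_i$. The initial forms
$$\ini_iG,\ x_1,\ \ldots,\ x_{n-2},\ \beta y^{s_i}$$
are a regular sequence, because $G$ is good. So $\gr\OO_{X_j,p_i}$ is the quotient of the polynomial ring by the first $j+1$ of them. In particular, multiplication by the equation of $X_{j+1}$ raises orders in $\OO_{X_j,p_i}$ by exactly $1$.

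The ring $\gr\OO_{C,p_i}$ is free of rank $J_is_i$ over the polynomial ring in a general linear combination of $x_{n-1}$ and $x_n$. Hence the ideal of elements of order at least $u$ in $\OO_{C,p_i}$ has colength asymptotic to $uJ_is_i/\omega_i=um_i^n$ as $u\to\infty$. Applying this to the powers of a nonzero element $f$ gives
\begin{equation}\label{eq-length}
\dim\OO_{C,p_i}/(f)\ge m_i^n\ord_if.
\end{equation}

Suppose $P|_{X_0}$ has order greater than $N$ at every $p_i$. Divide it by the largest possible power of the equation of $X_1$, restrict to $X_1$, and repeat. We arrive at a nonzero section of $(N-b)L$ on $C$, for some $b$, which has order greater than $N-b$ at every $p_i$. By \eqref{eq-length}, its degree is greater than $(N-b)\sum m_i^n=(N-b)L\cdot C$. This is absurd.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition \ref{prop-codim}]
Let $\cA$ be the affine space of $F\in H^0(dH)$ with $F(p_i)=0$ and $\partial_yF(p_i)=1$ for all $i$. It contains $F_*$. So there is an irreducible closed set $Z\subset\cA$ of codimension at most $c$ with $(p_1,\ldots,p_r,F)\in\cB$ for all $F\in Z$.

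For each monomial $z$ of weight less than $\Delta_i$ at $p_i$, use Lemma \ref{lem-jets} to choose $e_{i,z}\in H^0(dH)$ with
$$\ord_i(e_{i,z}-z)\ge\Delta_i,\qquad\ord_je_{i,z}\ge\Delta_j\quad(j\ne i).$$
Let $\tau\in\CC^*$. Choose positive integral powers $\lambda,\lambda_1,\ldots,\lambda_r$ of $\tau$, with exponents clearing the denominators of all weights, such that $\lambda=\lambda_i^{\Delta_i-1/s_i}$. Then
$$F_\tau(u,G)=\lambda^{-1}G+\sum_{i,z}\lambda_i^{1/s_i-w(z)}u_{i,z}e_{i,z}$$
parametrizes $\cA$, where $G\in W$ and $u=(u_{i,z})$ satisfies $u_{i,1}=0$ and $u_{i,y}=1$. Since $s_i\ge2$, every monomial other than $1$ and $y$ has $w(z)>1/s_i$. Thus the free coordinates of a fixed $F\in\cA$ tend to $0$ as $\tau\to0$. Let $Z_0$ be the fiber at $\tau=0$ of the closure of $\{(\tau,u,G):F_\tau(u,G)\in Z\}$. It is therefore nonempty, and it has pure dimension $\dim Z$.

Let $U_i$ be the space of Subsection \ref{ssec-local} with parameters $s_i,J_i,\omega_i$. By Lemma \ref{lem-jets}, the affine linear map
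$$(u,G)\longmapsto\overline F_i=\sum_zu_{i,z}z+\ini_iG\in U_i$$
is surjective. By Lemmas \ref{lem-local} and \ref{lem-good}, we can choose $(u,G)\in Z_0$ such that
\begin{equation}\label{eq-choice}\tag{$\ast\ast$}
G\text{ is good, and }\overline F_i\notin U_i(N,\mu_i)\text{ for all }i.
\end{equation}

Take $F_\nu=F_{\tau_\nu}(u_\nu,G_\nu)\in Z$ with $\tau_\nu\to0$ and $(u_\nu,G_\nu)\to(u,G)$. We suppress $\nu$ in $\lambda$ and $\lambda_i$. Let $\rho_i$ be the rescaling of the coordinates at $p_i$ which multiplies a monomial $z$ by $\lambda_i^{w(z)}$. The coefficients of the $e_{i,z}$ in $F_\nu$ are $o(|\lambda|^{-1})$. The operator $\lambda_i^{-1/s_i}\rho_i$ multiplies terms of weight $\Delta_i$ by $\lambda$, and terms of larger weight by $o(|\lambda|)$. Hence
\begin{equation}\label{eq-limits}
\lambda F_\nu\to G,\qquad\lambda_i^{-1/s_i}\rho_iF_\nu\to\overline F_i,
\end{equation}
the second limit being coefficientwise.

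By the definition of $\cB$, there are $P_\nu\in H^0(NL)$, not divisible by $F_\nu$, which lie in $(F_\nu)+\fm_{p_i}^{\mu_i}$ for all $i$. Subtracting multiples of $F_\nu$, we may take them in a fixed complement of $G\cdot H^0(NL-dH)$. After normalizing and passing to a subsequence, they converge to a section $P$ which is not divisible by $G$. We now work at a point $p_i$ given by Lemma \ref{lem-flag}.

Choose $T\ge N$ so large that the ideal $I$ of germs with $\ord_i>T$ lies in $\fm_{p_i}^{\mu_i}$. Let $\mathcal R$ be a graded complement of the ideal $(\ini_iG)$ in the polynomial ring. The linear map
$$A_{T-\Delta_i}\oplus(\mathcal R\cap A_T)\longrightarrow\OO_{Y,p_i}/I,\qquad(Q,R)\longmapsto QF+R,$$
is bijective for $F=G$, hence for $F=\lambda F_\nu$ with $\nu$ large. So $P_\nu$ has a remainder $R_\nu\in\mathcal R\cap A_T$ modulo $(F_\nu)+I$, and $R_\nu$ converges to the remainder $R$ of $P$ modulo $(G)+I$. By the choice of $i$, the polynomial $R$ has a nonzero term of weight at most $N$.

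Consequently, after normalization, a subsequence of $\rho_iR_\nu$ converges to a nonzero polynomial $\overline R\in\mathcal R\cap A_N$. We have $R_\nu\in(F_\nu)+\fm_{p_i}^{\mu_i}$. This condition passes to the limit in \eqref{eq-limits}, because $\overline F_i$ is smooth at the origin. So $\overline R\in(\overline F_i)+\fm^{\mu_i}$. The top form of a nonzero multiple of $\overline F_i$ is divisible by $\ini_iG$, so $\overline R$ is not such a multiple. Thus $\overline F_i\in U_i(N,\mu_i)$, contrary to \eqref{eq-choice}.
\end{proof}

\begin{example}\label{ex}
For $Y=\P^{n+1}$, $H=L=\OO(1)$ and $r=1$, the local model already gives an explicit bound. Take $s=\omega=1$, $J=d$ and $c=n$ in Lemma \ref{lem-local}. Then $U$ is an affine chart of the space of hypersurfaces of degree $d$ through a point, and such charts cover those which are smooth there. So $\cB$ has codimension greater than $n$ once $d\ge(2n+3)^n$. For instance, a very general surface $X\subset\P^3$ of degree $50$ has Picard number one and $\varepsilon(X,\OO(1))=5\sqrt2\notin\QQ$.

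For any fixed $r$ and large $d$, Theorem \ref{thm-main} gives more. Every curve $C$ on a very general surface of degree $d$ in $\P^3$ satisfies the Nagata type inequality
$$\deg C\ \ge\ \sqrt{d/r}\ \sum_{i=1}^r\mult_{p_i}C$$
at every choice of $r$ distinct points.
\end{example}

\end{document}
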